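\documentclass[letterpaper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dsg}{\operatorname{D}_{\mathrm{sg}}}
\newcommand{\Kinf}{K^{\mathrm{inf}}}
\newcommand{\stab}{\mathrm{stab}}
\newcommand{\cdh}{\mathrm{cdh}}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\gt}{gt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
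\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The generation time of the stabilized residue field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Dyckerhoff, the stabilized residue field generates the category of matrix factorizations of an isolated hypersurface singularity. We study how many cones this takes. To every such singularity in characteristic zero we attach a rational number $\vartheta$, defined by absolute differential forms on a resolution. We prove that the generation time is $\lfloor\vartheta\rfloor$ unless $\vartheta$ is an integer, in which case it is $\vartheta$ or $\vartheta-1$. The factorizations needed for the lower bound are produced by algebraic $K$-theory. We obtain explicit formulas for plane curves and Brieskorn--Pham singularities. Finally, we show that the integral case involves algebraic cycles, and that the generation time can depend on whether a coefficient of the equation is algebraic or transcendental.
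\end{abstract}

\tableofcontents

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero and let $R$ be the localization of $k[x_1,\dots,x_n]$ at the origin. We fix a polynomial $w$ of order at least two with an isolated critical point at the origin. We put $S=R/w$, write $\m$ for the maximal ideal of $R$ or $S$, and let $J\subset R$ be the ideal generated by the partial derivatives $w_1,\dots,w_n$. By finite determinacy, this covers all isolated hypersurface singularities over $k$ up to completion.

Dyckerhoff \cite[Theorem 4.1]{Dy} proved that the stabilized residue field $k^{\stab}$ is a compact generator of the homotopy category of matrix factorizations of $w$. Hence every factorization of finite rank is a summand of an iterated cone of sums of shifts of $k^{\stab}$. The least number of cones which suffices for all of them is the \emph{generation time} $\gt(w)$. Ballard, Favero and Katzarkov \cite[Proposition 4.11]{BFK} showed that $\gt(w)$ is less than twice the Loewy length of $S/JS$, and they computed it for $n=1$. In this work we give a formula which applies to every $w$.

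Adding a square in a new variable does not change $\gt(w)$, so we may assume $n=2p+2\geq4$. Let $U$ be the punctured spectrum of $S$. Let $X\to\Spec S$ be a log resolution with reduced exceptional divisor $E$ and $\m\cO_X=\cO_X(-F)$. We define $\vartheta(w)$ to be the largest real number $\rho$ for which the restriction map
\[
H^p\bigl(X,\Omega^p_{X/\Q}(\log E)(-\lceil\rho F\rceil)\bigr)\longrightarrow H^p(U,\Omega^p_{U/k})
\]
is non-zero. The forms on the left are taken over $\Q$. Our main result, Theorem \ref{main}, states that
\begin{equation}\label{formula}
\lceil\vartheta(w)\rceil-1\;\leq\;\gt(w)\;\leq\;\lfloor\vartheta(w)\rfloor .
\end{equation}
Thus $\gt(w)=\lfloor\vartheta(w)\rfloor$ whenever $\vartheta(w)$ is not an integer.

Section \ref{sect.hom} characterizes $\gt(w)$ exactly in terms of traces of endomorphisms. For a plane curve this already gives the answer: $\gt(w)+1$ is the least exponent $N$ such that $\m^N$ lies in the conductor.

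In Section \ref{sect.forms} we express these traces by differential forms and introduce $\vartheta$.

Section \ref{sect.main} contains the proof of (\ref{formula}). The main step is a Realization Lemma, which shows that suitable cohomology classes on $X$ are traces of maps $M\to\m^NM$. It also yields an exact formula when the normalized blow-up of $\m$ is regular.

Section \ref{sect.app} contains first applications. We bound $\gt(w)$ by the \L{}ojasiewicz exponent, and we show that
\[
\vartheta(x_1^{a_1}+\dots+x_n^{a_n})=\min_{j}\Bigl(\sum_i(a_i-1)\max(1,a_j/a_i)-\frac{na_j}{2}\Bigr).
\]

One would like a cohomological formula without the exception at integers, and with ordinary forms in place of absolute ones. Section \ref{sect.counter} gives counterexamples to the natural statements of both kinds. In the first, a cone is saved because a K3 surface has too few divisors. The second is a family of weighted homogeneous singularities whose generation time is larger at all algebraic parameters than at all transcendental ones, by a margin which can be made arbitrarily large. We do not have a closed formula which decides between the two values in (\ref{formula}) for every $w$ with $\vartheta(w)\in\Z$.

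We conclude with the relation to previous work. Upper bounds in the spirit of \cite{BFK}, by Loewy lengths and similar invariants of annihilating ideals, were obtained for more general rings in \cite{DT,Liu,DM,Ta}. For plane curves, Esentepe \cite{Es} identified the annihilator of the category with the conductor, which implies the lower bound in Corollary \ref{curves}.

The trace of Section \ref{sect.hom} is that of Auslander duality \cite{Au}, made explicit by Murfet \cite{Mu}. Lemma \ref{levin} is a version of a lemma of Levin \cite{Le}. The Realization Lemma was suggested by the theorem of Corti\~nas, Haesemeyer, Walker and Weibel \cite{CHWW} that the groups $H^p(V,\Omega^p_{V/\Q}(j))$, $p,j>0$, are summands of $K_0$ of the cone over a smooth projective variety $V$. Like their theorem, it rests on \cite{CHSW}. The passage between an endomorphism $f$ and the automorphism $1-tf$ goes back to Almkvist \cite{Al}. The cocycles of Section \ref{sect.app} are those of Carlson and Griffiths \cite{CG}.

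\section{Homological algebra of the residue field}
\label{sect.hom}

\subsection{Generation time}

We identify the homotopy category $[\MF(R,w)]$ of factorizations of finite rank with the singularity category $\Dsg(S)$, and with the stable category of maximal Cohen--Macaulay (MCM) modules \cite{Ei,Bu}. The object $k^{\stab}$ corresponds to $k$. The modules $M$, $M'$, $Q$ below are finitely generated over $S$.

Put $\langle k\rangle_{-1}=0$. Let $\langle k\rangle_N$ consist of the summands of extensions of an object of $\langle k\rangle_{N-1}$ by a finite sum of shifts of $k$. Then $\gt(w)$ is the least $N$ with $\langle k\rangle_N=\Dsg(S)$. It is unchanged by idempotent completion, hence by completing $R$ \cite[Theorem 5.7]{Dy}. A module killed by $\m^N$ lies in $\langle k\rangle_{N-1}$.

A morphism is a \emph{ghost} if it induces zero on $\Hom(k[i],-)$ for all $i$. By the ghost lemma \cite[Section 2]{BFK}, if some composite of $N$ ghosts is non-zero, then $\gt(w)\geq N$.

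\begin{lem}\label{square}
For a new variable $z$ we have $\gt(w+z^2)=\gt(w)$.
\end{lem}

\begin{proof}
Let $\Phi$ be the tensor product with the factorization $(z,z)$ and let $\Psi$ be restriction to $z=0$. Both $\Phi\Psi$ and $\Psi\Phi$ send an object $Y$ to $Y\oplus Y[1]$ \cite[Section 2]{Kn}. The Koszul description of $k^{\stab}$ shows that $\Phi(k^{\stab})$ is the stabilized residue field of $w+z^2$. Both inequalities follow.
\end{proof}

From now on we assume $n=2p+2$, unless stated otherwise.

\subsection{Traces}

The scheme $U=\Spec S\setminus\{\m\}$ is regular, and $\E=H^{2p+1}_\m(S)$ is the injective hull of $k$. For every module $Q$ we have a surjection $\delta:H^{2p}(U,Q)\to H^{2p+1}_\m(Q)$.

Lift the differential of a free resolution of $M$ to matrices $\tilde d$ over $R$ and write $\tilde d^{\,2}=w\chi$. Then $\chi$ defines a natural morphism $M\to M[2]$ in the derived category, the Eisenbud operator \cite{Ei}. Since $M|_U$ is a perfect complex, every endomorphism $f$ of $M$ has a trace
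\[
T(f)=\delta\,\tr\bigl((f\chi^p)|_U\bigr)\in\E .
\]

\begin{lem}\label{duality}
\begin{enumerate}[(1)]
\item If $f$ vanishes in $\Dsg(S)$, then $T(f)=0$.
\item If a map $h:M'\to M$ of MCM modules is non-zero in $\Dsg(S)$, then $T(hg)\neq0$ for some $g:M\to M'$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $f$ factors through a perfect complex $P$. By cyclicity, the trace of $f\chi^p$ on $U$ is that of a morphism $P\to P[2p]$. It therefore extends to $\Spec S$ and is killed by $\delta$.

(2) By local duality, the pairing $(h',\delta\zeta)\mapsto\delta\tr(h'\zeta)$ identifies $H^{2p+1}_\m(M^*\otimes M')$ with the Matlis dual of $\Hom_S(M',M)$. So there is a class
\[
\zeta\in H^{2p}(U,M^*\otimes M')=\Ext^{2p}_U(M,M')
\]
which pairs non-trivially with $h$, and trivially with all maps factoring through free modules. The latter condition gives $\delta(\phi\zeta y)=0$ for all $y:S\to M$ and $\phi:M'\to S$. By local duality again, $\delta(\zeta y)=0$ in $H^{2p+1}_\m(M')$.

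Since $M'$ is MCM, there is an exact sequence
\[
\Ext^{2p}_S(M,M')\to\Ext^{2p}_U(M,M')\to\Hom_S(M,H^{2p+1}_\m(M')),
\]
in which $\zeta$ maps to $y\mapsto\delta(\zeta y)$. Hence $\zeta$ lifts to $\Ext^{2p}_S(M,M')$. The $2$-periodic resolution of $M$ shows that every class in this group has the form $g\chi^p$.
\end{proof}

\subsection{A criterion}

\begin{lem}\label{levin}
For every module $M$ and all $j\gg0$, the inclusion $\m^{j+1}M\subset\m^jM$ is a ghost.
\end{lem}

\begin{proof}
Write $w=\sum x_ih_i$ with $h_i\in\m$. By \cite[Lemma 4.2]{Dy} and the self-duality of the Koszul complex, the morphisms from the shifts of $k$ to a module $Q$ are computed, naturally in $Q$, by the $\Z/2$-graded complex
\[
({\textstyle\bigwedge^*}k^n\otimes Q,\;s_0+s_1).
\]
Here $s_0$ is contraction with $(x_i)$ and $s_1$ is, up to sign, exterior multiplication by $(h_i)$.

For $j\gg0$, every $s_0$-cycle in $\bigwedge^ik^n\otimes\m^{j+1}M$ equals $s_0b$ for some $b\in\bigwedge^{i+1}k^n\otimes\m^jM$ \cite[IV.A.3]{Se}. Let $c$ be an $(s_0+s_1)$-cycle with coefficients in $\m^{j+1}M$. Its component of lowest exterior degree is an $s_0$-cycle, so it equals $s_0b$ as above. Then $c-(s_0+s_1)b$ still has coefficients in $\m^{j+1}M$, and it starts in a higher degree. By induction, $c$ is the boundary of an element with coefficients in $\m^jM$.
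\end{proof}

\begin{theo}\label{criterion}
Let $N\geq0$. Then $\gt(w)\geq N$ if and only if some module $M$ has an endomorphism $f$ with $f(M)\subset\m^NM$ and $T(f)\neq0$.
\end{theo}

\begin{proof}
If $\gt(w)\geq N$, choose an MCM module $M\notin\langle k\rangle_{N-1}$. It is not a summand of $M/\m^NM$ in $\Dsg(S)$, so $\m^NM\to M$ is non-zero there. Let $M'\to\m^NM$ be an MCM approximation, which is an isomorphism in $\Dsg(S)$. Apply Lemma \ref{duality}(2) to the composite $h:M'\to M$ and put $f=hg$.

Conversely, given $f$, its restriction to $\m^jM$ has the same trace, because $\m^jM$ and $M$ agree on $U$. By Lemma \ref{duality}(1) this restriction is non-zero in $\Dsg(S)$. It factors through the $N$ inclusions $\m^{j+N}M\subset\dots\subset\m^jM$, which are ghosts for $j\gg0$.
\end{proof}

\begin{cor}\label{curves}
Let $n=2$, let $\bar S$ be the normalization of $S$ and let $\mathfrak c=(S:\bar S)$. Then $\gt(w)=\max\{N:\m^N\not\subset\mathfrak c\}$.
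\end{cor}

\begin{proof}
Here $T(f)$ is the class of $\tr(f)$ in $K/S$, where $K$ is the total ring of fractions. If $f(M)\subset\m^NM$, then computing on the lattice $\bar SM\subset M\otimes K$ gives $\tr(f)\in\m^N\bar S$. Every element of $\m^N\bar S$ occurs, as multiplication on $M=\bar S$. So $\gt(w)\geq N$ if and only if $\m^N\bar S\not\subset S$.
\end{proof}

\section{Differential forms and the threshold}
\label{sect.forms}

From now on we assume $p\geq1$. Then $S$ is a normal domain and $H^j(U,\cO_U)=0$ for $0<j<2p$.

\subsection{Forms on the punctured spectrum}

Put $H=H^p(U,\Omega^p_{U/k})$. We have exact sequences
\begin{equation}\label{conormal}
0\to\Omega^{i-1}_{U/k}\xrightarrow{\;dw\wedge\;}\Omega^i_{R/k}|_U\to\Omega^i_{U/k}\to0 .
\end{equation}
Let $\kappa\in H^1(U,T_U)$ be the class of the sequence for $i=1$. Up to sign, the connecting maps of (\ref{conormal}) are given by contraction with $\kappa$. Define
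\[
\lambda:H\to\E,\qquad\lambda(\eta)=\delta(\kappa^p\lrcorner\,\eta).
\]

\begin{lem}\label{link}
The map $\lambda$ is injective with image $(0:_\E J)$. Moreover $H^p(U,\Omega^{p+2}_{U/k})=0$.
\end{lem}

\begin{proof}
The middle term of (\ref{conormal}) is free. Hence the connecting map $H^{2p-i}(\Omega^i_{U/k})\to H^{2p-i+1}(\Omega^{i-1}_{U/k})$ is bijective for $2\leq i\leq p$. For $i=1$ it is injective, and its image is the kernel of $dw$ on $H^{2p}(U,\cO_U)=\E$. In the same way, $H^p(\Omega^{p+2}_{U/k})$ is a quotient of $H^0(\Omega^{2p+2}_{U/k})=0$.
\end{proof}

For an endomorphism $f$ of a coherent sheaf on $U$ with Atiyah class $\At$, put
\[
\tau(f)=\tr(f\circ\At^p)\in H .
\]
We use the same notation for endomorphisms of $S$-modules.

\begin{lem}\label{atiyah}
There is a constant $c\in\Q^\times$ such that $T(f)=c\,\lambda(\tau(f))$ for all $f$. In particular, $T$ may be replaced by $\tau$ in Theorem \ref{criterion}.
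\end{lem}

\begin{proof}
Let $\nabla\tilde d$ be the entrywise differential of $\tilde d$, with values in $\Omega^1_{R/k}$. Its image with values in $\Omega^1_{U/k}$ represents $\pm\At$. Differentiating $\tilde d^{\,2}=w\chi$ gives
\[
\tilde d\cdot\nabla\tilde d+\nabla\tilde d\cdot\tilde d\equiv\chi\,dw\pmod w .
\]
This says that the connecting morphism of (\ref{conormal}) takes $\At$ to $\pm\chi$. Therefore $\chi^p=\pm(1\otimes\kappa^{\otimes p})\circ\At^{\otimes p}$ on $U$. Since $\kappa$ has odd degree, $\kappa^{\otimes p}$ is alternating, and pairing with it factors through $\Omega^p_{U/k}$. Now take traces.
\end{proof}

\subsection{Forms on a resolution}

By a \emph{resolution} we mean a projective birational morphism $\pi:X\to\Spec S$, which is an isomorphism over $U$, such that $X$ is regular and $\m\cO_X=\cO_X(-F)$ is invertible. It is a \emph{log resolution} if $E=F_{\mathrm{red}}$ has simple normal crossings.

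\begin{defi}
For a log resolution $X$ and a real number $\rho\geq0$, let $H_\rho\subset H$ be the image of $H^p(X,\Omega^p_{X/\Q}(\log E)(-\lceil\rho F\rceil))$. We put
\[
\vartheta(w)=\sup\{\rho:H_\rho\neq0\}.
\]
\end{defi}

We will see that $H_0\neq0$ (proof of Theorem \ref{main}) and that $\vartheta(w)<\infty$ (Corollary \ref{loj}). As $\lceil\rho F\rceil$ is a left continuous step function with rational jumps, the supremum is attained and is rational.

\begin{lem}
The subspaces $H_\rho$ do not depend on $X$.
\end{lem}

\begin{proof}
It suffices to compare two log resolutions related by a morphism $r:X'\to X$. Logarithmic forms pull back to logarithmic forms, and $r^*F=F'$. So pullback preserves the condition of vanishing to order at least $\rho F$, which gives one inclusion.

Since $E'$ is the reduced preimage of $E$, pullback also maps the sheaves $\Omega^j(\log E)(\lceil\rho F\rceil-E)$ to their analogues on $X'$. A given class on $X'$ is defined on a model of $r$ which is a proper birational morphism of smooth $\Q$-varieties. There Grothendieck duality turns the last pullback, in the complementary degree, into a map
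\[
Rr_*\,\Omega^p_{X'}(\log E')(-\lceil\rho F'\rceil)\to\Omega^p_X(\log E)(-\lceil\rho F\rceil)
\]
which is the identity over $U$. This gives the other inclusion.
\end{proof}

\section{The generation time}
\label{sect.main}

This section is devoted to the following theorem.

\begin{theo}\label{main}
Let $n=2p+2\geq4$.
\begin{enumerate}[(1)]
\item We have $\lceil\vartheta(w)\rceil-1\leq\gt(w)\leq\lfloor\vartheta(w)\rfloor$.
\item If the normalized blow-up $X$ of $\m$ is regular, then $\gt(w)$ is the largest $N$ for which $H^p(X,\Omega^p_{X/\Q}(-NF))\to H$ is non-zero.
\end{enumerate}
\end{theo}

\subsection{Reduction to the Realization Lemma}

\begin{prop}\label{extend}
Let $X$ be a resolution. If $f$ is an endomorphism of $M$ with $f(M)\subset\m^NM$, then $\tau(f)$ lies in the image of $H^p(X,\Omega^p_{X/\Q}(-NF))$.
\end{prop}

\begin{proof}
Let $\cF$ be the quotient of $\pi^*M$ by the sections supported on $E$. Then $f$ induces a map $\cF\to\m^N\cF\cong\cF(-NF)$. As $X$ is regular, $\cF$ is perfect. The class $\tr(f\circ\At^p)$, formed with the Atiyah class of $\cF$ over $\Q$, is the required lift.
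\end{proof}

The main point is a partial converse.

\begin{theo}[Realization Lemma]\label{realize}
Let $X$ be a resolution, let $N\geq1$ and let $\eta\in H^p(X,\Omega^p_{X/\Q}(-NF))$. Assume one of the following.
\begin{enumerate}[(a)]
\item $X$ is a log resolution and $\eta$ comes from $H^p(X,\Omega^p_{X/\Q}(\log E)(-E-NF))$.
\item $\cO_X(-F)$ is ample.
\end{enumerate}
Then the image of $\eta$ in $H$ equals $\tau(f)$ for an endomorphism $f$ of a module $M$ with $f(M)\subset\m^NM$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose $\gt(w)\geq N$. By Theorem \ref{criterion}, Lemma \ref{atiyah} and Proposition \ref{extend}, the map $H^p(X,\Omega^p_{X/\Q}(-NF))\to H$ is non-zero for every resolution. This gives $H_0\neq0$ and the upper bounds in (1) and (2).

If $1\leq N<\rho$ and $H_\rho\neq0$, then $\lceil\rho F\rceil\geq E+NF$. So case (a) of Theorem \ref{realize} and Theorem \ref{criterion} give $\gt(w)\geq N$. This proves (1). On the normalized blow-up $\cO_X(-F)$ is ample, so (2) follows in the same way from case (b).
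\end{proof}

\subsection{Infinitesimal $K$-theory}

Schemes are essentially of finite type over $k$. Until the end of this section, forms, Hochschild homology $\HH$, cyclic homology $\HC$ and negative cyclic homology $\HN$ are taken over $\Q$. We use the following results.

\begin{enumerate}[(K1)]
\item The homotopy fibre $\Kinf$ of the Chern character $K\to\HN$ satisfies cdh descent \cite[Section 4]{CHSW}. In particular, let $Z\to Y$ be proper and an isomorphism outside a closed subscheme $Y_0$ with preimage $Z_0$. Then the sequence
\[
\Kinf_0(Y)\to\Kinf_0(Z)\oplus\Kinf_0(Y_0)\to\Kinf_0(Z_0)
\]
is exact.
\item For regular $V$ we have the Hochschild--Kostant--Rosenberg decomposition $\HH_0(V)=\bigoplus_iH^i(V,\Omega^i)$. For arbitrary $V$, the cdh sheafification of $\HH$ has $\pi_0$ equal to $\bigoplus_iH^i_{\cdh}(V,\Omega^i)$, naturally in $V$ \cite[Theorem 2.2]{CHW}.
\item An endomorphism $f$ of a perfect complex on $U$ has a class $[f]\in\HH_0(U)$. The image of this class in $H$ is $\pm\tau(f)/p!$. This is the formula for the boundary-bulk map with potential zero; see \cite{KP} and \cite[Theorem 1.2]{CKK}.
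\end{enumerate}
We write $D:K_1\to\HH_1$ for the Dennis trace, which factors through the Chern character. Connes' operator $B$ is the composite $\HH_0\to\HC_0\to\HN_1\to\HH_1$.

In the situation of Theorem \ref{realize}, put $L=\cO_X(-NF)$ and
\[
Z=\Spec_X\bigoplus_{j\geq0}L^j,\qquad A=\bigoplus_{j\geq0}\Gamma(X,L^j),\qquad Y=\Spec A .
\]
Let $q:Z\to X$ be the projection and $t:q^*L\to\cO_Z$ the tautological map. Over $U$ we have $Z|_U=U\times\A^1$ with coordinate $t$. Since $L$ is globally generated, $Z$ is proper over an affine space over $S$. Hence $A$ is finitely generated over $A_0=S$ and $Z\to Y$ is proper.

Let $Y'$ be the localization of $Y$ at the maximal ideal $\m\oplus A_{>0}$ and let $Z'=Z\times_YY'$. We regard $\tilde\eta=t\cdot q^*\eta\in H^p(Z',\Omega^p)$ as an element of $\HH_0(Z')$.

\begin{lem}\label{lift}
There are $\alpha\in K_1(Z')$ and $\gamma\in\HH_1(Y')$ with $B\tilde\eta=D(\alpha)+\gamma|_{Z'}$.
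\end{lem}

\begin{proof}
Let $Y_0\subset Y'$ be defined by $\m$ in case (a) and by $A_{>0}$ in case (b), and let $Z_0$ be its preimage. In both cases $Z'\to Y'$ is an isomorphism outside $Y_0$. The scheme $Z_0$ is supported on $q^{-1}(E)$ in case (a), and on $\{t=0\}$ in case (b). Sections of $\Omega^p(\log E)(-E)$ restrict to zero on each component of $E$. So in both cases $\tilde\eta$ is represented by a \v{C}ech cocycle of forms which pull back to zero on every regular scheme mapping to $Z_0$. By resolution of singularities, $\tilde\eta$ vanishes in $H^p_{\cdh}(Z_0,\Omega^p)$.

Let $\beta\in\HN_1(Z')$ be the image of $\tilde\eta$, and let $\nu\in\Kinf_0(Z')$ be the boundary of $\beta$. By (K1), the natural map $\HH\to\HC\to\HN[-1]\to\Kinf$ factors through the cdh sheafification of $\HH$. By (K2), it follows that $\nu|_{Z_0}=0$. By (K1) again, $\nu$ is the pullback of a class $\nu'\in\Kinf_0(Y')$ with $\nu'|_{Y_0}=0$.

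Since $Y'$ is local and $Y_0$ is not empty, $K_0(Y')=\Z$ injects into $K_0(Y_0)$. Hence $\nu'$ maps to zero in $K_0(Y')$, and it is the boundary of some $\beta'\in\HN_1(Y')$. Then $\beta-\beta'|_{Z'}$ has zero boundary, so it is the Chern character of some $\alpha\in K_1(Z')$. Now pass to $\HH_1$.
\end{proof}

\subsection{From $K_1$ to endomorphisms}

For a coherent sheaf $\cF$ on $X$ and a map $f:\cF\to\cF\otimes L$, we obtain an endomorphism $1-tf$ of $q^*\cF$. Looking at terms of lowest degree in $t$ shows that it is injective.

\begin{lem}\label{almkvist}
Every $\alpha\in K_1(Z')$ has the form
\[
\alpha=q^*\alpha_0+[1-tf_1]-[1-tf_2],
\]
where $\alpha_0\in K_1(X)$ and the $f_i:\cF_i\to\cF_i\otimes L$ are such that $1-tf_i$ is invertible on $Z'$.
\end{lem}

\begin{proof}
The class $\alpha$ comes from the open set $Z_g=\{g\neq0\}$ for some $g\in A$ with constant term $1$. Write $g=1+g_1t+\dots+g_rt^r$ with $g_j\in\Gamma(X,L^j)$. As $X$ is regular, homotopy invariance and localization \cite{Qu} give an exact sequence
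\[
K_1(X)=K_1(Z)\to K_1(Z_g)\to G_0(V(g)).
\]
It suffices to show that the class of each coherent sheaf $\mathcal G$ on $V(g)$ is, up to sign, the boundary of some $[1-tf]$.

The scheme $V(g)$ misses the zero section. In the coordinate $s=1/t$ on the dual line bundle, it is the open part $\{s\neq0\}$ of the scheme
\[
\Sigma=\{s^r+g_1s^{r-1}+\dots+g_r=0\},
\]
which is finite over $X$. Extend $\mathcal G$ to a coherent sheaf on $\Sigma$. Let $\cF$ be its direct image on $X$, and let $f:\cF\to\cF\otimes L$ be multiplication by $s$. Locally the cokernel of $1-tf$ is $\cF[t]/(1-tf)=\cF[s^{-1}]$, so this cokernel is $\mathcal G$. Thus $1-tf$ is invertible on $Z_g$ and has boundary $\pm[\mathcal G]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
The scheme $Z'$ contains $U[\eps]=U\times\Spec\Q[\eps]$, the first order neighbourhood of the zero section over $U$, where $t$ restricts to $\eps$. We have $\HH_1(\Q[\eps])=\Q\,d\eps$. Restriction and the K\"unneth formula define a map
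\[
\partial:\HH_1(Z')\to\HH_1(U[\eps])\to\HH_0(U)\otimes\Q\,d\eps=\HH_0(U).
\]
We evaluate $\partial$ on the terms in Lemmas \ref{lift} and \ref{almkvist}.

The class $\tilde\eta$ restricts to $\eta|_U\otimes\eps$. Since $B$ is a derivation for the K\"unneth product, $\partial B\tilde\eta=\eta|_U$.

The group $\HH_1(Y')=\Gamma(Y',\Omega^1)$ is generated by elements $a\,db$ with global functions $a$ and $b$. So $\partial\gamma$ lies in the summand $H^0(U,\cO_U)$ of $\HH_0(U)$, and it maps to zero in $H$ because $p\geq1$.

The restriction of $q^*\alpha_0$ is pulled back from $U$, so $\partial D(q^*\alpha_0)=0$.

Finally, a pair $(\cF,f)|_U$ defines a dg functor from perfect complexes over $\Q[s]$ to perfect complexes on $U$, sending $\Q[s]$ to $\cF|_U$ and $s$ to $f$. After base change to $\Q[\eps]$, it takes the class of the unit $1-\eps s$ to $[1-\eps f]$. The Dennis trace of this unit is $d\log(1-\eps s)=-s\,d\eps-\eps\,ds$. By naturality, $\partial D[1-tf]=-[f]$.

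Altogether, $\eta|_U$ and $[f_2]-[f_1]$ have the same image in $H$. By (K3), this image is $\tau(f|_U)$, where $f$ is a rational multiple of $(-f_1)\oplus f_2$ on $\cF=\cF_1\oplus\cF_2$.

It remains to pass to a module. Put $M_j=\Gamma(X,\cF(-jF))$. The direct image of $\cF$ on the blow-up of $\m$ is coherent, so $\bigoplus_{j\geq0}M_j$ is finitely generated over $\bigoplus_j\m^j$. For $j\gg0$, the natural map $M_{j+N}\to M_j$ therefore has image $\m^NM_j$. Its composite with $f:M_j\to M_{j+N}$ is an endomorphism of $M=M_j$ with image in $\m^NM$, and it restricts to $f|_U$.
\end{proof}

\section{First applications}
\label{sect.app}

\subsection{An explicit cocycle}

In this section we compute with forms over $k$. For upper bounds on $\vartheta$ this is enough. For lower bounds we assume that $w$ has coefficients in $\overline\Q$ and choose resolutions and cocycles over $\overline\Q$. There absolute and relative forms agree, so pulling back to $k$ gives absolute classes.

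On $\{w_i\neq0\}$ the vector field $\partial_i/w_i$ splits (\ref{conormal}), and $\kappa$ is represented by the differences of these fields. Contracting $dx_1\cdots dx_n$ with any one of them gives the same generator $\omega$ of $\Omega^{2p+1}_{U/k}$. Hence $\xi=\kappa^p\lrcorner\,\omega\in H^p(U,\Omega^{p+1}_{U/k})$ is represented by the \v{C}ech cocycle
\[
\xi_I=\pm\frac{\bigwedge_{j\notin I}dx_j}{\prod_{i\in I}w_i},\qquad|I|=p+1=n/2 .
\]
For $\eta\in H$ we have
\begin{equation}\label{pairing}
\eta\wedge\xi=\pm\lambda(\eta)\,\omega\quad\text{in }H^{2p}(U,\Omega^{2p+1}_{U/k})=\E\,\omega .
\end{equation}

We identify a component of $E$ with its valuation $v$, normalized by $v(\m)=1$. For a rational form $\varphi$, let $v(\varphi)$ be its order as a section of $\Omega^*(\log E)$. Thus $v(dg)\geq v(g)$, and twisting by $-\lceil\rho F\rceil$ imposes the conditions $v(\varphi)\geq\rho$.

Given generators $g_i$ of an $\m$-primary ideal and integers $e_i$, choose a log resolution on which the fractional ideal $\sum_ig_i\cO_X(e_iF)$ is invertible. Let $X_i$ be the open set where the $i$-th summand generates it, and put $X_I=\bigcap_{i\in I}X_i$. We call these the \emph{charts of $(g_i,e_i)$}. They cover $X$, and $X_i\cap U=\{g_i\neq0\}$. If $v$ meets $X_I$, then $v(g_i)-e_i$ takes its minimal value at each $i\in I$.

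\begin{lem}\label{upper}
Suppose that $w_i$ is invertible on $X_i\cap U$, and that $v(\xi_I)\geq-\rho$ whenever $v$ meets $X_I$. Then $\vartheta(w)\leq\rho$.
\end{lem}

\begin{proof}
The class $\xi$ extends to $H^p(X,\Omega^{p+1}_{X/k}(\log E)(\lfloor\rho F\rfloor))$. Let $\eta\in H_{\rho'}$ with $\rho'>\rho$. Since $\lceil\rho'F\rceil-\lfloor\rho F\rfloor\geq E$, the product $\eta\wedge\xi$ extends to $H^{2p}(X,\Omega^{2p+1}_{X/k})$. This group vanishes by the Grauert--Riemenschneider theorem. So $\eta=0$ by (\ref{pairing}) and Lemma \ref{link}.
\end{proof}

Suppose now that $w$ is weighted homogeneous of degree $h$, with positive integer weights $q_i$. The socle of $R/J$ has degree $\sigma=\sum_i(h-2q_i)$, and $\xi$ has degree $-\sigma/2$. Let $\iota$ be contraction with the Euler field $\sum_iq_ix_i\partial_i$.

\begin{lem}\label{socle}
If $\sigma>0$ and the homogeneous polynomial $g$ spans the socle of $R/J$, then $g\,\iota\xi\neq0$ in $H$.
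\end{lem}

\begin{proof}
Since $w\in J$, the module $(0:_\E J)$ is faithful over $R/J$. So $g\xi\neq0$ by (\ref{pairing}) and Lemma \ref{link}. The same lemma shows that the class $d(g\xi)$ vanishes. Cartan's formula now gives $d(g\,\iota\xi)=\frac\sigma2\,g\xi\neq0$.
\end{proof}

\subsection{The \L{}ojasiewicz exponent}

Let $\ell=\inf\{a/b:\m^a\subset\overline{J^b}\}$ be the \L{}ojasiewicz exponent of the gradient of $w$, where the bar denotes integral closure in $R$.

\begin{cor}\label{loj}
For every $n\geq3$, even or odd, we have $\gt(w)\leq\frac n2(\ell-1)$. For even $n$ the same bound holds for $\vartheta(w)$.
\end{cor}

\begin{proof}
Use the charts of $(w_i,0)$, and note that $v(J)\leq\ell$. For $n=2p+2$ we get $v(\xi_I)\geq(p+1)(1-v(J))$.

For $n=2p+1$ we pass to $w+z^2$ and use only the charts of $w_1,\dots,w_n$. Since $w$ is integral over $\m J$ \cite[Section 7.1]{HS}, we have $2v(z)=v(w)\geq1+v(J)$. Hence
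\[
v(\xi_I)\geq p+v(z)-(p+1)v(J)\geq(p+\tfrac12)(1-v(J)).
\]
In both cases Lemma \ref{upper} and Theorem \ref{main} apply.
\end{proof}

\subsection{Brieskorn--Pham singularities}

\begin{theo}\label{bp}
Let $w=x_1^{a_1}+\dots+x_n^{a_n}$, with $n\geq1$ arbitrary and all $a_i\geq2$. Put
\[
\phi(\mu)=\sum_i(a_i-1)\max(1,\mu/a_i)-\frac{n\mu}2,\qquad\Lambda=\min_j\phi(a_j).
\]
Then $\lceil\Lambda\rceil-1\leq\gt(w)\leq\lfloor\Lambda\rfloor$. For even $n\geq4$ we have $\vartheta(w)=\Lambda$.
\end{theo}

\begin{proof}
The function $\phi$ is convex, piecewise linear and non-negative for $\mu>0$. It decreases for small $\mu$ and does not decrease for large $\mu$. So $\Lambda$ is its minimum on $\mu>0$. Adding a square does not change $\phi$ on $\mu\geq2$, so we may assume $n=2p+2\geq4$. With $v_i=v(x_i)$ we have
\[
v(\xi_I),\;v(\iota\xi_I)\;\geq\;\sum_jv_j-\sum_{i\in I}a_iv_i .
\]

For the upper bound, let $\mu$ be one of the $a_j$. Use the charts of $(x_i^{a_i},e_i)$ with $e_i=\max(a_i-\mu,0)$. Let $v$ meet $X_I$ and put $\nu=\min_i(a_iv_i-e_i)$. Some $v_i$ equals $1$, so $\nu\leq\mu$. Also $v_j\geq\max(1,\nu/a_j)$ for all $j$. Therefore
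\[
-v(\xi_I)\leq\frac{n\nu}2+\sum_je_j-\sum_j\max(1,\nu/a_j).
\]
The right side is non-decreasing in $\nu$ because $a_j\geq2$, and at $\nu=\mu$ it equals $\phi(\mu)$. By Lemma \ref{upper}, $\vartheta(w)\leq\Lambda$.

If all $a_i$ equal $2$, then $\Lambda=0$ and we are done. Otherwise $\eta=\prod_jx_j^{a_j-2}\cdot\iota\xi$ is non-zero by Lemma \ref{socle}. Use the charts of $(x_i^{a_i},0)$. If $v$ meets $X_I$ and $\mu=\min_ia_iv_i$, then
\[
v(\eta_I)\geq\sum_j(a_j-1)v_j-\frac{n\mu}2\geq\phi(\mu)\geq\Lambda .
\]
So $\eta\in H_\Lambda$.
\end{proof}

For example, $w=x^5+y^5+z^b$ with $b\geq5$ has $\Lambda=b-\frac12$, so $\gt(w)=b-1$. The bound of \cite{BFK} is $2b+9$.

\subsection{Weighted homogeneous singularities}

\begin{prop}\label{weighted}
Let $w$ be weighted homogeneous with $\sigma>0$, let $n=2p+2\geq4$ and let $q=\min_iq_i$.
\begin{enumerate}[(1)]
\item We have $\vartheta(w)\leq\sigma/2q$.
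\item Suppose that $w$ has coefficients in $\overline\Q$. Let $y\notin J$ be a product of $N$ variables. If $\deg y<\sigma/2$, then $\gt(w)\geq N$. If $\deg y=\sigma/2$, then $H^p(X,\Omega^p_{X/\Q}(-NF))\to H$ is non-zero for a log resolution $X$.
\end{enumerate}
\end{prop}

\begin{proof}
Use the charts of $(g_i,0)$, where the $g_i$ are powers of the $w_i$ of one common degree. Let $v$ meet $X_I$ and put $\gamma=\min_iv(x_i)/q_i$, so that $0<\gamma\leq1/q$. Every homogeneous polynomial $g$ satisfies $v(g)\geq\gamma\deg g$. A variable attaining the minimum has a power in $J$, so equality holds for some $w_i$, and hence for all $w_i$ with $i\in I$. It follows that $v(\xi_I)$ and $v(\iota\xi_I)$ are at least $-\gamma\sigma/2$. Lemma \ref{upper} gives (1).

For (2), choose a homogeneous $g$ such that $gy$ spans the socle, and put $\eta=g\,\iota\xi$. Then $y\eta\neq0$ by Lemma \ref{socle}. We have $v(y)\geq N$ and $v(\eta_I)\geq\gamma(\sigma/2-\deg y)$. If $\deg y<\sigma/2$, this gives $\vartheta(w)>N$, so $\gt(w)\geq N$.

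If $\deg y=\sigma/2$, we must see that $\eta_I$ has no logarithmic pole along $v$. Adjoin a root $s$ with $s^{\deg w_i}=w_i$ for one $i\in I$, and put $x_j'=x_j/s^{q_j}$. The form $\eta_I$ has degree zero and is killed by $\iota$, so it is given by the same expression in the $x_j'$. The $x_j'$ are integral at $v$, and the $w_i(x')$ with $i\in I$ are units. So $\eta_I$ becomes regular on a finite extension of the valuation ring, and is therefore regular at $v$.
\end{proof}

\section{Two counterexamples}
\label{sect.counter}

\subsection{Integral threshold}

If $w$ is the sum of $x^{2a}$ and three squares, then $\gt(w)=\vartheta(w)=a-1$ by Lemma \ref{square}, Corollary \ref{curves} and Theorem \ref{bp}. The next example shows that the other value in (\ref{formula}) also occurs. It also shows that the formula of Theorem \ref{main}(2) fails on general resolutions.

\begin{theo}
Let $w=x^2+y^3+u^7+uz^{36}$. Then $\vartheta(w)=42$, and $H^1(X,\Omega^1_{X/\Q}(-42F))\to H$ is non-zero for a log resolution $X$. However, $\gt(w)=41$.
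\end{theo}

\begin{proof}
The weights are $(21,14,6,1)$, with $h=42$ and $\sigma=84$. One checks directly that $z^{42}$ is not in $J=(x,y^2,7u^6+z^{36},uz^{35})$. Proposition \ref{weighted} gives the first two claims, and Theorem \ref{main} gives $\gt(w)\geq41$. It remains to show that $\tau(f)=0$ whenever $f(M)\subset\m^{42}M$.

We first reduce to graded modules. Let $C=k[x,y,u,z]/(w)$ and let $U_C$ be the complement of the origin in $\Spec C$. Then $H=H^1(U_C,\Omega^1_{U_C/k})$ is graded. It vanishes in degrees above $42$ by (\ref{pairing}), since $\E\,\omega$ lives in non-positive degrees.

After multiplying $f$ by a unit, we may assume that $M$ and $f:M\to\m^{42}M$ are defined over $C$. The Rees module $\bigoplus_{j\in\Z}C_{\geq j}M\,t^{-j}$ is a finitely generated graded module over $\bigoplus_jC_{\geq j}t^{-j}\cong C[t]$, where $\deg t=-1$. It is flat over $k[t]$, and $t^{-42}f$ is an endomorphism of degree $42$. Forming $\tau$ relative to $k[t]$ gives an element of degree $42$ in $H[t]$, which is therefore independent of $t$. Comparing $t=1$ and $t=0$, we get $\tau(f)=\tau(\bar f)$, where $\bar f$ is the induced endomorphism of the associated graded module $\bar M$.

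Since $\m^{42}\subset(z^{42})+C_{\geq43}$, we have $\bar f(\bar M)\subset z^{42}\bar M$. So $\bar f$ is nilpotent on the $z$-power torsion of $\bar M$. On the quotient by this torsion we have $\bar f=z^{42}f_0$, with $f_0$ of degree zero. Such endomorphisms form a finite dimensional algebra, so $f_0$ acts by scalars on the factors of a finite filtration. The trace $\tau$ is additive along filtrations, and $\tau(\mathrm{id})=\pm c_1$. Hence $\tau(f)$ is $z^{42}$ times a linear combination of first Chern classes of line bundles on $U_C$. It suffices to show that $\Pic(U_C)$ is finite.

The element $z$ is prime and has weight one. So $\Pic(U_C)=\Pic(V)$ for the smooth affine surface $V=\{x^2+y^3+u^7+u=0\}$. The projection to $u$ presents $V$ as an open part of an elliptic K3 surface, which appears in Kond\=o's list \cite{Ko}. The complement consists of the zero section and a fibre of type $II^*$ at infinity, and these curves span a lattice of rank $10$.

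For a primitive $36$th root of unity $\zeta$, the automorphism $(x,y,u)\mapsto(\zeta^3x,\zeta^2y,\zeta^6u)$ multiplies the regular $2$-form $dy\,du/x$ by $\zeta^5$. So the transcendental lattice has rank at least $[\Q(\zeta):\Q]=12$. The Picard number is therefore $10$, and $\Pic(V)$ is finite.
\end{proof}

\subsection{Transcendental coefficients}

\begin{theo}\label{arith}
For an integer $c\geq2$ and $a\in k\setminus\{0,4^{-4}\}$, let
\[
w_a=x_1^4+x_2^4+x_3^4+x_1x_2x_3z^c+az^{4c}.
\]
If $a$ is algebraic over $\Q$, then $\gt(w_a)\geq5c-2$. If $a$ is transcendental, then $\gt(w_a)\leq4c+8$.
\end{theo}

\begin{proof}
We have $w_a=G(x_1,x_2,x_3,z^c)$ for a quartic form $G(x_1,x_2,x_3,u)$. The quartic and its section by $u=0$ are smooth, so the singularity is isolated. The weights are $(c,c,c,1)$, and $\sigma/2=5c-1$.

The Jacobian algebra of $w_a$ surjects onto $\operatorname{Jac}(G)[z]/(z^c-u)$, which is free over $\operatorname{Jac}(G)$ with basis $1,\dots,z^{c-1}$. Among the products of a variable with a partial derivative of $G$, the only ones involving fourth powers or $x_1x_2x_3u$ are $4x_i^4+x_1x_2x_3u$ and $4au^4+x_1x_2x_3u$. So $u^4\neq0$ in $\operatorname{Jac}(G)$, and hence $z^{5c-2}\notin J$. For algebraic $a$, Proposition \ref{weighted} gives $\gt(w_a)\geq5c-2$.

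If $a$ is transcendental, choose a derivation of $k$ sending $a$ to $1$, and let it act on the coefficients of elements of $R$. Applying it to the equation $d^2=w_a$ of a factorization shows that $z^{4c}$ acts as zero on $\Dsg(S)$. So does $J$, by the same argument with the $\partial_i$. Hence so does $x_i^4$, which is congruent to $az^{4c}$ modulo $J$.

The cone of a zero map splits. So every MCM module $M$ is a summand of $M/\mathfrak qM$ in $\Dsg(S)$, where $\mathfrak q$ is generated by the regular sequence $x_1^4,x_2^4,z^{4c}$. The complete intersection $S/\mathfrak q$ has socle degree $13c-1$. A monomial $x^\alpha z^j$ which is non-zero in it satisfies $j\leq4c-1$ and $c|\alpha|+j\leq13c-1$, whence $|\alpha|+j\leq4c+8$. Thus $M\in\langle k\rangle_{4c+8}$.
\end{proof}

With forms over $k$ in the definition of $\vartheta$, the proof of Proposition \ref{weighted} would give a threshold greater than $5c-2$ for every $a$. For $c\geq11$, Theorem \ref{arith} therefore shows that Theorem \ref{main} becomes false if $\Omega_{X/\Q}$ is replaced by $\Omega_{X/k}$.

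\begin{thebibliography}{CHWW}

\bibitem[Al]{Al} G. Almkvist, \emph{The Grothendieck ring of the category of endomorphisms}, J. Algebra 28 (1974).

\bibitem[Au]{Au} M. Auslander, \emph{Functors and morphisms determined by objects}, in: Representation theory of algebras (Philadelphia, 1976), Dekker, 1978.

\bibitem[BFK]{BFK} M. Ballard, D. Favero, L. Katzarkov, \emph{Orlov spectra: bounds and gaps}, Invent. Math. 189 (2012); arXiv:1012.0864.

\bibitem[Bu]{Bu} R.-O. Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. 262, AMS, 2021.

\bibitem[CG]{CG} J. Carlson, P. Griffiths, \emph{Infinitesimal variations of Hodge structure and the global Torelli problem}, in: Journ\'ees de g\'eom\'etrie alg\'ebrique d'Angers, Sijthoff and Noordhoff, 1980.

\bibitem[CKK]{CKK} K. Chung, B. Kim, T. Kim, \emph{A chain-level HKR-type map and a Chern character formula}, arXiv:2109.14372.

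\bibitem[CHSW]{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting, C. Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008).

\bibitem[CHWW]{CHWW} G. Corti\~nas, C. Haesemeyer, M. Walker, C. Weibel, \emph{$K$-theory of cones of smooth varieties}, J. Algebraic Geom. 22 (2013).

\bibitem[CHW]{CHW} G. Corti\~nas, C. Haesemeyer, C. Weibel, \emph{$K$-regularity, cdh-fibrant Hochschild homology, and a conjecture of Vorst}, J. Amer. Math. Soc. 21 (2008).

\bibitem[DT]{DT} H. Dao, R. Takahashi, \emph{Upper bounds for dimensions of singularity categories}, arXiv:1203.1683.

\bibitem[DM]{DM} S. Dey, Y. Mifune, \emph{Upper bounds for dimensions of singularity categories and their annihilators}, arXiv:2408.12206.

\bibitem[Dy]{Dy} T. Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).

\bibitem[Ei]{Ei} D. Eisenbud, \emph{Homological algebra on a complete intersection, with an application to group representations}, Trans. Amer. Math. Soc. 260 (1980).

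\bibitem[Es]{Es} \"O. Esentepe, \emph{The cohomology annihilator of a curve singularity}, arXiv:1807.05471.

\bibitem[HS]{HS} C. Huneke, I. Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge Univ. Press, 2006.

\bibitem[KP]{KP} B. Kim, A. Polishchuk, \emph{Atiyah class and Chern character for global matrix factorizations}, arXiv:1907.11441.

\bibitem[Kn]{Kn} H. Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. 88 (1987).

\bibitem[Ko]{Ko} S. Kond\=o, \emph{Automorphisms of algebraic K3 surfaces which act trivially on Picard groups}, J. Math. Soc. Japan 44 (1992).

\bibitem[Le]{Le} G. Levin, \emph{Poincar\'e series of modules over local rings}, Proc. Amer. Math. Soc. 72 (1978).

\bibitem[Liu]{Liu} J. Liu, \emph{Annihilators and dimensions of the singularity category}, arXiv:2202.09584.

\bibitem[Mu]{Mu} D. Murfet, \emph{Residues and duality for singularity categories of isolated Gorenstein singularities}, Compos. Math. 149 (2013).

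\bibitem[Qu]{Qu} D. Quillen, \emph{Higher algebraic $K$-theory I}, in: Lecture Notes in Math. 341, Springer, 1973.

\bibitem[Se]{Se} J.-P. Serre, \emph{Local algebra}, Springer, 2000.

\bibitem[Ta]{Ta} R. Takahashi, \emph{Uniformly dominant local rings and Orlov spectra of singularity categories}, arXiv:2412.00669.

\end{thebibliography}

\end{document}
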